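\documentclass{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Complex}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}

\title[Divergence of the $1/d$ expansion]
{Divergence of the $1/d$ expansion for the critical temperature of the
Ising and $O(N)$ models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The critical temperature of the nearest-neighbor $O(N)$ model on $\Z^d$ has
a formal expansion in powers of $1/d$, introduced for the Ising model by
Fisher and Gaunt in 1964. We prove that this series diverges for every
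$N\geq 1$. Its coefficients grow factorially, oscillate in sign, and to
leading order do not depend on $N$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of the coefficients in the $1/d$ expansion of
the critical temperature of the classical ferromagnets on $\Z^d$. Fix an
integer $N\geq 1$. In the $O(N)$ model each site $x$ carries a spin
$\sigma_x$ on the sphere $|\sigma|^2=N$ in $\Real^N$. The Gibbs weight,
relative to the uniform measure, is $\exp(\beta\sum\sigma_x\cdot\sigma_y)$,
with the sum taken over nearest-neighbor pairs. The case $N=1$ is the Ising
model. Let $\chi=\sum_x\langle\sigma_0^1\sigma_x^1\rangle$ be the
susceptibility, regarded as a power series in $\beta$, and put
$m=2d\beta$ and $z=1/d$. Then
\begin{equation}\label{eq:chi}
\frac1\chi=1-m+\sum_{k\geq1}p_k(m)z^k
\end{equation}
for certain polynomials $p_k$. Hence $1/\chi$ vanishes at exactly one formal
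power series
$$m_N(z)=1+\sum_{n\geq1}a_n(N)z^n .$$
This is the $1/d$ expansion of the critical point \cite{FS,BP}. Its
reciprocal is the expansion of the critical temperature, divided by the
mean-field value. Our aim is to prove that
\begin{equation}\label{eq:goal}
\limsup_{n\to\infty}\left(\frac{|a_n(N)|}{n!}\right)^{1/n}>0
\end{equation}
for every $N$, and to find the asymptotic behavior of $a_n(N)$.

The expansion is due to Fisher and Gaunt \cite{FG}, who obtained
$$\frac{1}{m_1}=1-\frac1q-\frac{4}{3q^2}-\frac{13}{3q^3}
-\frac{979}{45q^4}-\frac{2009}{15q^5}-\cdots,\qquad q=2d.$$
Gerber and Fisher \cite{GF} computed the corresponding terms for general
$N$. They also treated the exactly solvable spherical model, $N=\infty$.
There the role of $m_N$ is played by the asymptotic expansion
\begin{equation}\label{eq:G}
d\int_0^\infty\bigl(e^{-t}I_0(t)\bigr)^d\dd t\sim
G(z)=\sum_{n\geq0}\gamma_nz^n
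\end{equation}
of the Green function of simple random walk at the origin, and they found
that this series diverges. Butera and Pernici \cite{BP} carried the Ising
series to order twelve; its coefficients change sign at order eleven. As
they point out, the series for finite $N$ are presumed to be only
asymptotic, but this had been established for the spherical model alone. We
know of no later result for any finite $N\geq1$. For the related expansion
of the critical point of self-avoiding walk \cite{HS}, Graham \cite{Gr}
proved an upper bound $C^nn!$ on the coefficients.

To state our theorem, let $t_*\approx1.2796+2.9804i$ be the zero of
$I_0-I_1$ in the upper half-plane which is closest to the origin. Here $I_j$
is the modified Bessel function. Using the principal logarithm, set
$$A=Re^{i\theta}=-\log\bigl(e^{-t_*}I_0(t_*)\bigr),\qquad
\kappa=\left(\frac{2|t_*|}{\pi R}\right)^{1/2}.$$
Numerically, $R\approx1.620$, $\theta\approx0.346$, and
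$\kappa\approx1.129$.

\begin{thm}\label{t:main}
There is a real constant $\varphi$ such that, for each integer $N\geq1$,
$$a_n(N)=\frac{n!}{R^n\sqrt n}
\left(\kappa\cos(n\theta+\varphi)+O(n^{-1/4})\right)$$
as $n\to\infty$. The coefficients of $1/m_N$ satisfy the same formula with
the opposite sign. Only the implied constant depends on $N$.
\end{thm}

The leading term is that of $\gamma_n$, so the spherical model governs the
large orders for every $N$. We remark that the theorem is a statement about
the formal series. We neither use nor prove that this series is asymptotic
to the true critical point as $d\to\infty$, and we do not address Borel
summability.

\begin{cor}\label{c:main}
For every $N\geq1$, the series $m_N$ and $1/m_N$ have radius of convergence
zero, and the upper limit in \eqref{eq:goal} equals $1/R$. From some order
on, the positive and the negative coefficients of either series come in
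alternating runs of length nine or ten.
\end{cor}

The difficulty is that $a_n(N)$ is a sum of terms of both signs, and the
cancellation among them is exponentially large in $n$. We place the problem
in a family depending on a complex parameter $\lambda$, in which
$\lambda=0$ gives the spherical model and $\lambda=1$ the $O(N)$ model. The
$n$th coefficient becomes a polynomial in $\lambda$. We estimate its terms
of degree at most $\delta n$ diagram by diagram, with the sharp constant
$R$. The remaining terms are controlled by Cauchy's inequality, because the
polynomial obeys a crude bound which does not get worse on large discs.

Section \ref{s:bessel} contains the facts about Bessel functions that we
need. In Section \ref{s:diagrams} we bound the $1/d$ expansion of an
arbitrary bridgeless Feynman diagram. The complex family is defined, and the
crude bound proved, in Section \ref{s:family}. Theorem \ref{t:main} and
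Corollary \ref{c:main} are proved in Section \ref{s:proof}.

The letters $C$ and $c$ stand for positive constants, not always the same.
They may depend on $N$, but never on $n$, on $\lambda$, or on the graph
under consideration. We write $[z^k]X$ for the coefficient of $z^k$ in a
series $X$.

\section{Some properties of Bessel functions}\label{s:bessel}

Here we study the function whose Taylor coefficients give the series
\eqref{eq:G}. This approach to the spherical model is that of \cite{GF}; see
also \cite[Section 2]{Gr}. We give proofs, since we shall need explicit
bounds on the whole disc of convergence.

Let $F(t)=e^{-t}I_0(t)$ and $r_j=I_j/I_0$. Let $f=-\log F$, with $f(0)=0$,
so that $f'=1-r_1$. Let $g$ be the inverse of $f$ near $0$. The substitution
$t=g(\zeta)$ in \eqref{eq:G} gives
\begin{equation}\label{eq:gamma}
\gamma_n=n!\,[\zeta^n]g'(\zeta).
\end{equation}
We shall use the following four facts.

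(a) The numbers $e^{-t}I_j(t)=e^{-t}I_{-j}(t)$ are the Fourier coefficients
of $e^{-t(1-\cos k)}$. So if $\Re t\geq0$, Parseval's identity gives
$|F(t)|\leq1$ and $|e^{-t}I_j(t)|\leq2^{-1/2}$ for $j\geq1$. Also
$F(t)\to0$ as $t\to\infty$ in this half-plane.

(b) The zeros $\tau$ of $I_0$ are purely imaginary, and
$r_1(t)=\sum_\tau(t-\tau)^{-1}$, summed in conjugate pairs. Thus $\Re r_1$
has the sign of $\Re t$, and the zeros of $F'=e^{-t}(I_1-I_0)$ lie in
$\Re t>0$.

(c) We have $I_j/I_{j-1}=t/(2j+tI_{j+1}/I_j)$, and this ratio tends to $0$
as $j\to\infty$. If $|t|\leq2$, downward induction shows that it is at most
$1/2$ in modulus for $j\geq3$. Hence
$$|I_j(t)/I_{j-1}(t)|\leq|t|/3\quad(j\geq2),\qquad |r_1(t)|\leq3 .$$

(d) The zeros of $I_0(t)-I_1(t)=J_0(-it)-iJ_1(-it)$ are tabulated in
\cite{Mac}. The only ones with $|t|\leq6$ are $t_*$ and $\overline{t_*}$,
and $|t_*-(1.2796+2.9804i)|<10^{-4}$. This is the only numerical result that
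we take from the literature.

If $F'(t)=0$, the Wronskian relation $I_0K_1+I_1K_0=1/t$ gives
\begin{equation}\label{eq:critval}
\frac1{F(t)}=te^t\bigl(K_0(t)+K_1(t)\bigr)
=\sqrt{2\pi t}\int_0^\infty\Bigl(1+\frac{s}{2t}\Bigr)^{1/2}
\frac{e^{-s}}{\sqrt{\pi s}}\dd s .
\end{equation}
Since $\Re t>0$, the integral has real part at least $1$, and it differs
from $1+1/(8t)$ by at most $3/(128|t|^2)$. With (d) this yields
$|A-(1.5230+0.5478i)|<0.003$. In particular,
\begin{equation}\label{eq:R}
1.615<R<1.625,\qquad 9<\pi/\theta<10 .
\end{equation}

\begin{lemma}\label{l:left}
Suppose that $g$ is holomorphic in the disc $|\zeta|<R'$, where $R'<\infty$.
Then $g$ is bounded there, and $|g(\zeta)|\leq|\zeta|$ whenever
$\Re g(\zeta)<0$.
\end{lemma}

\begin{proof}
By (b), $f$ continues to the half-plane $\Re t<0$ and satisfies
$\Re f'\geq1$ there. Hence $|f(t)|\geq|t|$ in that half-plane.

Let $U$ be the part of the disc where $\Re g<0$. Since
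$F(g(\zeta))=e^{-\zeta}$, (a) shows that $U$ contains the left half of the
disc. On $U$ we have $\Re g'=\Re(1/f'(g))>0$, so a point of $U$ stays in $U$
as it moves to the left. Therefore $U$ is connected. The function
$f(g(\zeta))-\zeta$ takes values in $2\pi i\Z$ on $U$ and vanishes near $0$,
so it vanishes on $U$. This gives $|g(\zeta)|\leq|\zeta|$ on $U$. Off $U$ we
have $\Re g\geq0$ and $|F(g)|\geq e^{-R'}$, so $g$ is bounded by (a).
\end{proof}

\begin{prop}\label{p:g}
The Taylor series of $g$ has radius of convergence $R$. The function $g$ is
continuous on $|\zeta|\leq R$, and the integrals of $|g'|$ over the circles
$|\zeta|=\rho\leq R$ are bounded. There is a real $\varphi$ such that
$$\gamma_n=\frac{n!}{R^n\sqrt n}
\left(\kappa\cos(n\theta+\varphi)+O(n^{-1})\right).$$
\end{prop}

\begin{proof}
Let $R'$ be the radius of convergence. We first show that $R'\leq1.79$. We
combine the formula $\pi iI_0(t)=K_0(te^{-\pi i})-K_0(t)$ with the error
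bounds for Hankel's expansion \cite[\S10.40(iii)]{DLMF} and the bound
$|K_0(t)|\leq|\pi/2t|^{1/2}e^{-\Re t}$. For $\Re t>0$ and $\Im t\geq0$ they
give
$$F(t)=\frac{1+\epsilon(t)}{\sqrt{2\pi t}},\qquad
|\epsilon(t)|\leq\frac1{8|t|}+\frac{9e^{\pi/(8|t|)}}{32|t|^2}+e^{-2\Re t}.$$
Follow the real axis from $0$ to $|t_*|$, and then the circle $|t|=|t_*|$ up
to $t_*$. On the arc $|\epsilon|<0.15$, so
$$|f(t)|\leq\tfrac12|\log(2\pi t)|-\log0.85<1.617+0.163=1.78 .$$
The same bound holds on the segment, where $f$ is increasing. If $R'>1.79$,
then $g(f(t))=t$ along the whole path. This is impossible, because
$f'(t_*)=0$.

Let $|\zeta_0|=R'$. By Lemma \ref{l:left}, the cluster set of $g$ at
$\zeta_0$ is compact and connected. It lies in the discrete set
$\{F=e^{-\zeta_0}\}$, so it is a single point $t_0$. If $F'(t_0)\neq0$, then
$g$ continues across $\zeta_0$. If $F'(t_0)=0$ and $|t_0|>6$, then
\eqref{eq:critval} gives $\Re\zeta_0\geq\frac12\log(12\pi)>1.8$, which is
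impossible. So at a singular point $t_0$ is $t_*$ or $\overline{t_*}$, and
$\zeta_0$ is $A$ or $\overline A$. As $g$ has real coefficients, $R'=R$ and
the singular points on the circle are exactly $A$ and $\overline A$.

From $r_1'=1-r_1/t-r_1^2$ we get $f''(t_*)=1/t_*$. Hence near $A$ the
function $g$ is a convergent series
$t_*+\kappa_0(1-\zeta/A)^{1/2}+\cdots$ in powers of $(1-\zeta/A)^{1/2}$,
with $\kappa_0^2=-2t_*A$. This gives the bound on the integrals of $|g'|$.
Darboux's method, applied to \eqref{eq:gamma}, gives the formula for
$\gamma_n$.
\end{proof}

Since $I_0(g(\zeta))=e^{g(\zeta)-\zeta}\neq0$, the functions
$$b_j(\zeta)=r_j(g(\zeta))$$
are holomorphic in $|\zeta|<R$ and continuous up to the boundary. Note that
$b_0=1$ and $b_{-j}=b_j$.

\begin{lemma}\label{l:b}
Let $j\geq1$ and $|\zeta|\leq\rho\leq R$. Then $|b_j(\zeta)|\leq3.6$, and
$$|b_j(\zeta)|\leq(1.72^\rho-1)^j\quad\text{if }\rho\leq1,\qquad
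|b_j(\zeta)|\leq0.72\,\rho^{3.4}\quad\text{if }\rho\geq1 .$$
\end{lemma}

\begin{proof}
If $\Re g(\zeta)\geq0$, then (a) gives $|b_j|\leq e^R/\sqrt2<3.6$. Otherwise
$|g(\zeta)|\leq R$ by Lemma \ref{l:left}, and (c) gives $|b_j|\leq3$.

Reversion of the series
$f(t)=t-\frac{t^2}{4}+\frac{t^4}{64}-\frac{t^6}{576}+\frac{11t^8}{49152}
+O(t^{10})$
shows that $2^n\gamma_n$, for $n=0,\dots,8$, equals
$$1,\ 1,\ 3,\ 12,\ 60,\ 355,\ 2380,\ 17430,\ 134190 .$$
Since $b_1=1-1/g'$, we find, with $u=\zeta/2$,
$$b_1=u+\frac{u^2}2-\frac{u^4}4-\frac{7u^5}{24}-\frac{17u^6}{72}
-\frac{11u^7}{72}-\frac{13u^8}{192}+\cdots .$$
Let $\rho\leq1$. The terms of degrees $4$ to $8$ contribute at most
$0.030\rho^4$. By Parseval's identity and the Cauchy--Schwarz inequality,
the later terms contribute at most
$3.6(\rho/R)^9(1-R^{-2})^{-1/2}\leq0.062\rho^9$. Thus
$$|b_1|\leq\frac\rho2+\frac{\rho^2}8+0.092\rho^4
\leq0.542\rho+0.147\rho^2+0.026\rho^3+0.003\rho^4\leq1.72^\rho-1 .$$
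In particular $|b_1|\leq0.72\rho$. Integrating $g'=1/(1-b_1)$, we get
$$|g(\zeta)|\leq-\frac{\log(1-0.72\rho)}{0.72}\leq\rho+0.77\rho^2
\leq\min\bigl(2,\,3(1.72^\rho-1)\bigr).$$
The bound for $j\geq2$ now follows from (c).

For $\rho\geq1$ we apply the three circles theorem, with the bound $0.72$ at
radius $1$ and the bound $3.6$ at radius $R$. Here $\log5/\log R<3.4$.
\end{proof}

\section{Feynman diagrams and their $1/d$ expansions}\label{s:diagrams}

The purpose of this section is to show that no diagram has coefficients
which grow at a faster exponential rate than $n!R^{-n}$, and that each
additional cycle gains a factor $1/n$.

Our graphs are finite, and may have loops and multiple edges. A {\em cut} is
the set of edges between a set of vertices and its complement, and a
{\em bond} is a minimal non-empty cut. Throughout the section $\Gamma$ is
connected and {\em bridgeless}, meaning that it has no cut of size one. It
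has $E\geq1$ edges, $V$ vertices, and cycle number $L=E-V+1$. Two edges are
{\em in series} if they lie on the same cycles; for distinct edges this
means that they form a cut. We call the equivalence classes of this relation
{\em series classes}, and write $j(\Gamma)$ for the size of the largest one.

Orient each edge $e$ from $e^-$ to $e^+$. For an even function $P$ on $\Z^d$
set
$$\Gamma[P]=\sum_x\prod_eP(x_{e^+}-x_{e^-}),$$
where $x$ runs over the maps from the vertices to $\Z^d$ which send one
chosen vertex to $0$. Let $D$ be the step distribution of simple random
walk, with convolution powers $D^k$, and let $D_+=\sum_{k\geq1}D^k$. We
shall study
$$\cA_\Gamma(z)=\Gamma[D_+]=\sum_{k_e\geq1}W_k,\qquad
W_k=\sum_x\prod_eD^{k_e}(x_{e^+}-x_{e^-}).$$

Let us check that this is a formal power series in $z$. Let
$\cY\subset\Z^E$ be the set of gradients of integer-valued functions on the
vertices. The kernel of $e^{dtD}$ is $\prod_{i=1}^dI_{x^i}(t)$, where $x^i$
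are the coordinates of $x$. Therefore
\begin{equation}\label{eq:Phi}
\sum_{k_e\geq0}W_k\prod_e\frac{(dt_e)^{k_e}}{k_e!}=\Phi(t)^d,\qquad
\Phi(t)=\sum_{y\in\cY}\prod_eI_{y_e}(t_e).
\end{equation}
As $\Gamma$ is bridgeless, $\Phi(t)=1+O(|t|^2)$. It follows that $W_k$ is a
polynomial in $z$ which vanishes to order at least $\frac12\sum k_e$. If all
$k_e\geq1$, it also vanishes to order at least $L$. To see this, bound
$D^{k_e}$ by $1/(2d)$ on the edges outside a spanning tree, and then sum
over $x$. So $\cA_\Gamma$ is well defined, and
\begin{equation}\label{eq:order}
[z^k]\cA_\Gamma=0\quad\text{for }k<\max(L,E/2).
\end{equation}
When $\Gamma$ is a single loop, $\cA_\Gamma=G-1$.

By Fourier inversion, $\Phi(t)$ is the average of $\exp(\sum t_e\cos k_e)$
over all divergence-free flows $(k_e)$ with values in $\Real/2\pi\Z$. On
edges in series a flow takes the same value, up to sign. Contract all but
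one edge in each series class, and call the resulting graph $\Gamma^*$. It
has the same flows as $\Gamma$, its edges correspond to the series classes
$a$, and it has no cut of size one or two. Writing $\cY^*$ for its set of
gradients, we have
\begin{equation}\label{eq:Phistar}
\Phi(t)=\sum_{y\in\cY^*}\prod_aI_{y_a}(t_a),\qquad t_a=\sum_{e\in a}t_e .
\end{equation}

\begin{lemma}\label{l:contour}
Let $v_a\geq0$ with $\sum_av_a=1$, and label the classes so that $v_1$ is
the largest. Put $\rho=\min(2,R/v_1)$ and
$$\Delta(w)=\sum_{y\in\cY^*\setminus\{0\}}\prod_ab_{y_a}(v_aw),\qquad
S(w)=w-\log(1+\Delta(w)).$$
Then $|\Delta|\leq0.3$ in the disc $|w|\leq\rho$. The only zero of $S$ in
this disc is a simple zero at the origin, and
$$|S(w)|\geq R+\frac{1-v_1}{100}\quad\text{for }|w|=\rho .$$
\end{lemma}

\begin{proof}
For each bond $B$ of $\Gamma^*$ fix a vector $y^B\in\cY^*$ which equals
$\pm1$ on $B$ and $0$ elsewhere. Every $y\in\cY^*$ can be written as
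\begin{equation}\label{eq:bonds}
y=\sum_Bn_By^B,\qquad n_B\in\Z,\qquad|y_a|=\sum_{B\ni a}|n_B| .
\end{equation}
Indeed, up to a constant an integer-valued function is the sum of the
indicators of its upper level sets. Split each level set into its connected
components, and split the boundary of each component according to the
components of its complement.

Next take weights $\omega_a\geq0$. Write
$\omega^B=\prod_{a\in B}\omega_a$, $\Omega=\sum\omega_a$, and
$X=\prod(1+\omega_a)-1$, and let $e_i$ be the elementary symmetric functions
of the weights. Consider a family of $i$-element sets such that each
$(i-1)$-element set lies in at most one of them. By the inequality between
the arithmetic and harmonic means,
$i^2\omega^B\leq\Omega\sum_{a\in B}\omega^{B\setminus a}$. So the sum of
$\omega^B$ over the family is at most $\Omega e_{i-1}/i^2$.

The symmetric difference of two cuts is a cut. Hence every bond of
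$\Gamma^*$ has at least three edges, and any two bonds differ in at least
three edges. The previous paragraph then gives
\begin{equation}\label{eq:Y}
\sum_B\omega^B\leq\frac{\Omega(X-\Omega)}9\leq\frac{X^2}{36}.
\end{equation}
We shall also use the inequality
$\prod(1+s_i)/(1-s_i)\leq(1+Y)/(1-Y)$, valid for $s_i\geq0$ with
$Y=\sum s_i<1$.

Suppose first that $v_1\leq1/2$, so that $\rho=2$. Take
$\omega_a=1.72^{2v_a}-1$. Then $X=1.72^2-1$, and the sum $Y$ in \eqref{eq:Y}
is less than $0.107$. By Lemma \ref{l:b} and \eqref{eq:bonds},
$$1+|\Delta|\leq\prod_B\frac{1+\omega^B}{1-\omega^B}
\leq\frac{1+Y}{1-Y}<1.24 .$$

Now suppose that $v_1\geq1/2$. Let $\rho_1=v_1\rho\in[1,R]$ and
$\eta=\rho-\rho_1\leq1$. This time we give weights
$\omega_a=1.72^{\rho v_a}-1$ only to the edges $a\neq1$, so that
$X=1.72^\eta-1\leq0.72\eta$. As above,
$$Y_0=\sum_{B\not\ni1}\omega^B\leq\frac{X^2}{36},\qquad
Y_1=\sum_{B\ni1}\omega^{B\setminus1}\leq\frac{\Omega X}4\leq\frac{X^2}4 .$$
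Let $b$ be the supremum of $|b_j(\zeta)|$ for $j\geq1$ and
$|\zeta|\leq\rho_1$. Then
\begin{equation}\label{eq:Delta}
1+|\Delta|\leq\frac{1+Y_0}{1-Y_0}\left(1+\frac{2bY_1}{1-Y_1}\right)
\leq(1+0.0293\eta^2)(1+0.298\,b\eta^2).
\end{equation}
By Lemma \ref{l:b},
$b\eta^2\leq0.72\rho_1^{3.4}(2-\rho_1)^2\leq0.72\cdot1.202$. So again
$|\Delta|\leq0.3$.

In both cases $|\log(1+\Delta)|\leq1.2|\Delta|\leq0.36$, and Rouch\'e's
theorem gives the statement about zeros. If $\rho=2$, then on the circle
$|S|\geq1.64>R+0.01$. If $\rho<2$, then $\rho_1=R$ and
$1-v_1\leq\eta<0.385$. With $b\leq3.6$, \eqref{eq:Delta} gives
$|\Delta|\leq1.11\eta^2\leq0.43\eta$. Hence $|S|\geq R+\eta-0.52\eta$ on the
circle.
\end{proof}

For a set $U$ of edges write
$\partial_U=\prod_{e\in U}\partial/\partial t_e$. The next lemma is the
source of the factor gained for each cycle.

\begin{lemma}\label{l:amplitude}
Let $M>0$ be fixed. If $x_e\geq0$, $\sum x_e\leq M$, and $k\geq\max(1,E/2)$,
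then there is a spanning tree $T$ of $\Gamma$ such that
$$\sum_\pi k^{|\pi|}\prod_{U\in\pi}\partial_U\Phi(x)
\leq C^Ek^E\prod_{e\notin T}\Bigl(x_e+\frac1k\Bigr).$$
Here $\pi$ runs over the partitions of the edge set, and $C$ depends only on
$M$.
\end{lemma}

\begin{proof}
Let
$$\widetilde\Phi(s)=\sum_U\partial_U\Phi(x)\prod_{e\in U}s_e
=\sum_{y\in\cY}\prod_e\bigl(I_{y_e}(x_e)+s_eI_{y_e}'(x_e)\bigr).$$
The sum to be estimated is the coefficient of $\prod_es_e$ in
$\exp\bigl(k(\widetilde\Phi(s)-\widetilde\Phi(0))\bigr)$, a series with
non-negative coefficients.

Let $T$ be a spanning tree which minimizes $\sum_{e\in T}x_e$. Then for
$e\notin T$, every edge $e'$ on the path in $T$ between the ends of $e$ has
$x_{e'}\leq x_e$. Put $c_0=(1-r_1(M))/2>0$ and choose
$$s_e=\frac1k\quad(e\in T),\qquad s_e=\frac{c_0}{kx_e+1}\quad(e\notin T).$$
It suffices to prove that $\widetilde\Phi(s)-\widetilde\Phi(0)\leq CE/k$ for
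this choice.

Let $\psi_e(j)=(I_j(x_e)+s_eI_j'(x_e))/I_0(x_e)$. For $0\leq x\leq M$ we
have $I_j'(x)\leq I_0(x)$ and $\sum_jI_j(x)=\sum_jI_j'(x)=e^x$. For $j\neq0$
we also have $r_j(x)\leq r_1(x)\leq\min(x,r_1(M))$. It follows that
\begin{align*}
&\psi_e(0)\leq1+1/k,
&&\psi_e(j)\leq1-c_0\ \ (j\neq0),&&e\notin T,\\
&\textstyle\sum_j\psi_e(j)\leq(1+1/k)e^{x_e},
&&\textstyle\sum_{j\neq0}\psi_e(j)\leq C(x_e+1/k),&&e\in T.
\end{align*}
Note that $(1+1/k)^E\leq e^2$, and that $y\in\cY$ is determined by its
restriction to $T$. Telescoping the product gives
$$\widetilde\Phi(s)-\widetilde\Phi(0)\leq e^M\sum_e\sum_{y\in\cY}
s_e\frac{I_{y_e}'(x_e)}{I_0(x_e)}\prod_{e'\neq e}\psi_{e'}(y_{e'}).$$
Each $e\in T$ contributes at most $C/k$. So do the terms with a given
$e\notin T$ and $y_e=0$, since $s_er_1(x_e)\leq1/k$.

There remain the terms with $e\notin T$ and $y_e\neq0$. In such a term some
$e'$ on the path in $T$ between the ends of $e$ has $y_{e'}\neq0$, and then
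$s_e\leq1/(kx_{e'}+1)$. If $y$ is non-zero on exactly $p$ edges outside $T$,
there are $p$ choices of $e$, and the other edges outside $T$ give a factor
at most $e^2(1-c_0)^{p-1}$. As $p(1-c_0)^{p-1}$ is bounded, these terms sum
to at most
$$C\sum_{e'\in T}\frac{x_{e'}+1/k}{kx_{e'}+1}\leq\frac{CE}k .$$
\end{proof}

\begin{prop}\label{p:diagram}
There is a constant $C$ such that for every $\Gamma$ as above and every
$k\geq1$,
$$\bigl|[z^k]\cA_\Gamma\bigr|\leq C^E\,\frac{k!}{R^kk^L}\,
\max_{1\leq i\leq j(\Gamma)}\frac{k^i}{(i-1)!}.$$
\end{prop}

\begin{proof}
By \eqref{eq:order} we may assume that $E\leq2k$. Integrating
\eqref{eq:Phi} term by term shows that $\cA_\Gamma$ is the asymptotic
expansion, as $d\to+\infty$, of
$$\int e^{-d\sum t_e}\,\partial_1\cdots\partial_E\bigl(\Phi^d\bigr)\dd t
=\sum_\pi(d)_{|\pi|}\int e^{-d(\sum t_e-\log\Phi)}
\prod_{U\in\pi}\frac{\partial_U\Phi}{\Phi}\dd t .$$
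The integrals are over a small neighborhood of $0$ in $[0,\infty)^E$, and
$(d)_q=d(d-1)\cdots(d-q+1)$.

We change variables to $w\geq0$ and a point $u$ of the simplex
$\{u_e\geq0,\ \sum u_e=1\}$, by
$$v_a=\sum_{e\in a}u_e,\qquad t_e=\frac{u_e}{v_a}\,g(v_aw)\quad(e\in a).$$
Then $f(t_a)=v_aw$, and \eqref{eq:Phistar} shows that
$\sum t_e-\log\Phi(t)$ is the function $S(w)$ of Lemma \ref{l:contour}. The
Jacobian is
$$h(w,u)=w^{E-1}\prod_a\left(\frac{g(v_aw)}{v_aw}\right)^{|a|-1}g'(v_aw).$$
For a function $\psi$ holomorphic near $0$, taking $S$ as the variable of
integration gives
$$\int_0^\epsilon e^{-dS(w)}\psi(w)\dd w\sim
\sum_{i\geq1}\frac{(i-1)!}{d^i}\,
\operatorname*{Res}_{w=0}\frac{\psi(w)}{S(w)^i},$$
and in our case this is uniform in $u$.

We compute the residues on the circle $|w|=\rho$ of Lemma \ref{l:contour}.
There $|t_e|\leq Mu_e$, where $M=2\sup_{|\zeta|<R}|g(\zeta)/\zeta|$. Since
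$\Phi$ has non-negative Taylor coefficients,
$|\partial_U\Phi(t)|\leq\partial_U\Phi(Mu)$. Since $|S|\leq3$, we have
$|\Phi(t)|\geq e^{-M-3}$. Moreover $|v_aw|\leq1$ unless $v_a>1/2$, so
Proposition \ref{p:g} shows that the integral of $|h|$ over the circle is at
most $C^E$.

The term $d^p$ of $(d)_q$ contributes to $[z^k]\cA_\Gamma$ through the
residue with $i=k+p$. As $p\leq q\leq E\leq2k$, we have
$(k+p-1)!\leq(k-1)!(3k)^p$. Summing against the absolute values of the
coefficients of $(d)_q$ gives at most $(k-1)!(5k)^q$. On the circle,
$|S|^{-k-p}\leq R^{-k}e^{-k(1-\max v_a)/200}$. Lemma \ref{l:amplitude} now
yields
$$\bigl|[z^k]\cA_\Gamma\bigr|\leq C^E\,\frac{(k-1)!}{R^k}\,k^E
\sum_a\sum_T\int\exp\Bigl(-\frac k{200}\sum_{e\notin a}u_e\Bigr)
\prod_{e\notin T}\Bigl(u_e+\frac1k\Bigr)\dd u .$$

There are at most $E2^E$ pairs $(a,T)$. Of the $L$ edges outside $T$, at
most one belongs to $a$, and its factor is at most $2$. Integration over the
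variables in $a$ gives at most $1/(|a|-1)!$. Each of the other $E-|a|$
variables, integrated over $[0,\infty)$, gives $C/k$, and at least $L-1$ of
them give a further factor $C/k$. Thus each integral is at most
$C^Ek^{-(E-|a|)-(L-1)}/(|a|-1)!$, which proves the proposition.
\end{proof}

\section{A complex family of critical points}\label{s:family}

We now write the equation $1/\chi=0$ in terms of diagrams, insert the
parameter $\lambda$, and bound the solution for large $|\lambda|$.

\subsection{The linked cluster expansion}
Let $J$ be a symmetric matrix indexed by a finite set of sites; diagonal
entries are allowed. Let $Q_{xy}=\langle\sigma_x^1\sigma_y^1\rangle$ for the
weight $\exp(\frac12\sum_{x,y}J_{xy}\sigma_x\cdot\sigma_y)$. The logarithm
of the Laplace transform of a single spin is the even function
$$W(h)=\frac{|h|^2}2-\frac{|h|^4}{4(N+2)}+O(|h|^6).$$
In an external field $(h_x)$ the partition function is
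$\exp(\frac12\sum J_{xy}\nabla_{h_x}\cdot\nabla_{h_y})
\exp(\sum W(h_x))$.

Expanding this gives the linked cluster expansion \cite{Wo}. As a formal
series in $J$, $Q$ is a sum over connected graphs with two external legs, in
which the edges carry $J$ and the vertices carry derivatives of $W$ at $0$.
All degrees are even, so every bridge separates the two legs. Cutting the
bridges, and then summing over chains of vertices of degree two, we obtain
\begin{equation}\label{eq:dyson}
Q^{-1}=(1+\Sigma)^{-1}-J,\qquad
\Sigma_{xy}=\sum_{\Gamma\in\cG}w_\Gamma\sum_\xi
\prod_eP_{\xi(e^+)\xi(e^-)},\qquad P=\frac J{1-J}.
\end{equation}
Here $\cG$ is the set of connected bridgeless graphs with two labelled legs
in which every degree, counting legs, is even and at least four. The inner
sum is over the maps $\xi$ from vertices to sites which send the legs to $x$
and $y$.

For $\Gamma\in\cG$ we have $2E+2\geq4V$, that is,
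\begin{equation}\label{eq:EL}
E\leq2L-1 .
\end{equation}
The only graph with $L=1$ is therefore the single loop $\Gamma_0$. Its
weight is
$w_{\Gamma_0}=\frac12\sum_i\partial_i^2\partial_1^2W(0)=-1$.

To bound the other weights, label the vertices, at the cost of a factor
$1/V!$. There are at most $2^{2E+2}$ degree sequences, and
$(2E+2)(2E+1)(2E-1)!!$ ways of choosing the legs and pairing the other
half-edges. There are $N^E$ choices of spin components. A vertex of degree
$i$ contributes a derivative of $W$ of order $i$, divided by $i!$, and this
is at most $C^i$. Hence the graphs with given $E$ and $L$ satisfy
\begin{equation}\label{eq:weights}
\sum|w_\Gamma|\leq C^EE!/V!\leq C^EL! .
\end{equation}

The identities \eqref{eq:dyson} hold coefficient by coefficient on $\Z^d$.
There we take $J=\mu\delta_0+mD$, where $\delta_0$ is the identity kernel.
Since $|\sigma_x|^2$ is constant, $\mu$ has no effect on the model, and
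$$\frac1\chi=\frac1{1+\Pi}-\mu-m,\qquad
\Pi=\sum_{\Gamma\in\cG}w_\Gamma\,\Gamma[P].$$
By Section \ref{s:diagrams}, a term of $\Pi$ containing $b$ factors of $D$
vanishes to order at least $b/2$ in $z$. So $\Pi$ is a power series in $\mu$
and $z$ whose coefficients are polynomials in $m$. The choice $\mu=0$ gives
\eqref{eq:chi}.

From now on we choose $\mu=1-m$ instead, so that the equation $1/\chi=0$
becomes $\Pi=0$. We deform it to
\begin{equation}\label{eq:family}
\sum_{\Gamma\in\cG}\lambda^{E-1}w_\Gamma\,\Gamma[P]=0,
\qquad\lambda\in\Complex .
\end{equation}
The left side is a power series in $\mu$ and $z$, with coefficients which
are polynomials in $\lambda$. It has the form $-\mu+O(\mu^2)+O(z)$. Hence
\eqref{eq:family} has a unique solution $\mu\in z\Complex[\lambda][[z]]$,
and we set $m(z,\lambda)=1-\mu$. By construction $m(z,1)=m_N(z)$.

Since $1-J=m(1-D)$, we have
\begin{equation}\label{eq:P}
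P=\alpha D_++(\alpha-1)\delta_0,\qquad P(0)=\alpha G-1,
\qquad\text{where }\alpha=1/m .
\end{equation}
At $\lambda=0$ the equation reads $P(0)=0$, so $m(z,0)=G(z)$.

\subsection{A bound on large discs}
The point of the following proposition is that $C_1$ does not depend on
$\Lambda$.

\begin{prop}\label{p:crude}
There is a constant $C_1$ with the following property. For each
$\Lambda\geq1$ and all $n\geq n_0(\Lambda)$,
$$\bigl|[z^n]\,m(z,\lambda)^{\pm1}\bigr|\leq2(C_1n)^n
\quad\text{for }|\lambda|\leq\Lambda .$$
\end{prop}

We need two lemmas. The first uses a standard induction for polymer models;
see, for example, \cite{GK,Do}. We write $|J|$ for the matrix with entries
$|J_{xy}|$, and $\|\cdot\|_2$ for the operator norm on $\ell^2$.

\begin{lemma}\label{l:polymer}
There is a $c>0$ such that, on any finite set of sites, $\Sigma$ is a
holomorphic function of $J$ in the region $\bigl\||J|\bigr\|_2<c$, and
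satisfies $\|\Sigma\|_2\leq1$ there.
\end{lemma}

\begin{proof}
Let $Z(Y)$ be the partition function on a set $Y$ of sites, with the
diagonal of $J$ omitted. Expanding the exponentials gives, for $x\in Y$,
$$Z(Y)=Z(Y\setminus x)+\sum_{H\ni x}\phi(H)Z(Y\setminus H).$$
The sum is over connected multigraphs $H$ in $Y$ with at least one edge and
all degrees even, and $|\phi(H)|$ is at most the product of $N|J_{x'y'}|$
over the edges of $H$.

Such an $H$, with $k$ edges, has at most $k$ vertices and is traced by a
closed walk from $x$. So, if $c$ is small,
$$\sum_{H\ni x}|\phi(H)|\,2^{V(H)}\leq
\sum_{k\geq2}\bigl((2N|J|)^k\bigr)_{xx}\leq\frac12 .$$
By induction on $|Y|$ we get $Z(Y)\neq0$ and
$|Z(Y\setminus x)|\leq2|Z(Y)|$.

For $x\neq y$ we expand the numerator of $Q_{xy}$ in the same way. The
component containing $x$ is now traced by a walk from $x$ to $y$, so
$|Q_{xy}|\leq2N\sum_{k\geq1}((2N|J|)^k)_{xy}$. Also $Q_{xx}=1$ by symmetry.
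Thus $\|Q-1\|_2$ is small, and the lemma follows from
$\Sigma=(Q^{-1}+J)^{-1}-1$.
\end{proof}

Insert the factors $\lambda^{E-1}$ in the sum defining $\Sigma_{xy}$, and
expand in the entries of $J$. A monomial $\prod_{\{a,b\}}J_{ab}^{n_{ab}}$
corresponds to a multigraph $H$ on the sites, possibly with loops, in which
the edge $\{a,b\}$ has multiplicity $n_{ab}$. Let $c_H^{xy}(\lambda)$ be the
coefficient of this monomial. Let $\mathcal N^{xy}(H)$ be the number of
walks from $x$ to $y$, regarded as sequences of sites, which use each pair
$\{a,b\}$ exactly $n_{ab}$ times.

\begin{lemma}\label{l:euler}
The coefficient $c_H^{xy}$ vanishes unless $H$ is connected and bridgeless.
If $\Lambda\geq1$ and $|\lambda|\leq\Lambda$, then
$$|c_H^{xy}(\lambda)|\leq C^{E(H)}\Lambda^{2L(H)}\mathcal N^{xy}(H).$$
\end{lemma}

\begin{proof}
If $\Gamma$ contributes to $c_H^{xy}$, then $H$ is obtained from $\Gamma$ by
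subdividing edges and identifying vertices. So $H$ is connected and
bridgeless, and it becomes Eulerian when an edge from $y$ to $x$ is added.
Also $L(H)\geq L(\Gamma)$. By \eqref{eq:EL}, $c_H^{xy}$ is a polynomial of
degree at most $2L(H)$. It is therefore enough to treat $|\lambda|=1$.

The deformed sum equals $\lambda^{-1}\Sigma$, evaluated at the matrix
$J_\lambda=\lambda J(1-(1-\lambda)J)^{-1}$, because this substitution turns
$P$ into $\lambda P$. Entry by entry,
$|J_\lambda|\leq|J|(1-2|J|)^{-1}$. So Lemma \ref{l:polymer}, with a smaller
$c$, holds for the deformed sum.

Let $k_a$ be the degree of $a$ in $H$. By Schur's test the matrix
$n_{ab}(k_ak_b)^{-1/2}$ has norm at most $1$. Cauchy's inequality on the
polydisc $|J_{ab}|<c\,n_{ab}(k_ak_b)^{-1/2}$, with the other entries set to
zero, gives
$$|c_H^{xy}(\lambda)|\leq c^{-E(H)}\,
\frac{\prod_ak_a^{k_a/2}}{\prod_{\{a,b\}}n_{ab}!}.$$

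Now add the edge from $y$ to $x$, and orient the graph along an Euler
circuit. The out-degrees satisfy $o_a\geq k_a/2$ and $\sum o_a=E(H)+1$. By
the BEST theorem \cite{AB}, the number of Euler circuits of this digraph
which begin with the new edge is a positive integer multiple of
$\prod(o_a-1)!$. At most $\prod n_{ab}!$ of them give the same sequence of
sites. Hence $\mathcal N^{xy}(H)\geq\prod(o_a-1)!/\prod n_{ab}!$. Finally,
$k_a^{k_a/2}\leq(2o_a)^{o_a}\leq(4e)^{o_a}(o_a-1)!$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:crude}]
Grouping the multigraphs by their number $\ell$ of loops and their number
$b$ of other edges, we write \eqref{eq:family} as
\begin{equation}\label{eq:T}
\sum_{\ell+b\geq1}T_{\ell,b}\,\mu^\ell(1-\mu)^b=0,\qquad
T_{\ell,b}=(2d)^{-b}\sum_y\sum_Hc_H^{0y}(\lambda).
\end{equation}
We have $T_{1,0}=-1$. A bridgeless $H$ uses each of its coordinate
directions at least twice, so it uses at most $b/2$ directions. As in
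\cite{FG,Gr}, we sort by these directions:
$$T_{\ell,b}=(z/2)^b\sum_{q\leq b/2}\binom{1/z}{q}A_q .$$
Here $A_q$ is the sum of $c_H^{0y}$ over those $H$ in $\Z^q$ which use all
$q$ directions.

Let $d_0=C_1n$, where $C_1\geq2$ is an integer to be chosen, and let
$\ell+b\leq2n$. For $|z|=1/d_0$ and $q\leq n$ we have
$|\binom{1/z}q|\leq3^q\binom{d_0}q$. Thus $|T_{\ell,b}|$ is at most $3^b$
times the sum in \eqref{eq:T} taken in dimension $d_0$ and with absolute
values. As $T_{\ell,b}$ is a polynomial in $z$, the same holds for
$|z|\leq1/d_0$.

Consider a simple random walk of $b$ steps in $\Z^{d_0}$. Let $Y$ be the
number of steps which end at a site visited earlier, and let $\mathcal E$ be
the event that the walk uses at most $b/2$ directions. There are at most
$2^{\ell+b}$ ways of inserting $\ell$ pauses into the walk, and the
resulting walk traces a multigraph with cycle number $\ell+Y$. So Lemma
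\ref{l:euler} gives
$$|T_{\ell,b}|\leq C^{\ell+b}\Lambda^{2\ell}\,
\mathbb E\bigl[\Lambda^{2Y}1_{\mathcal E}\bigr].$$
With $q=\lfloor b/2\rfloor$ we have
$\mathbb P(\mathcal E)\leq\binom{d_0}q(q/d_0)^b\leq(2b/d_0)^{b/2}$. Given
the first $i-2$ steps, the probability that step $i$ ends at an earlier site
is at most $1/(2d_0)+2b/(2d_0)^2\leq1/d_0$. We apply this to even and to odd
$i$ separately, and use the Cauchy--Schwarz inequality. For
$d_0\geq\Lambda^8$ the result is
$\mathbb E[\Lambda^{4Y}]\leq(1+\Lambda^8/d_0)^b\leq2^b$. One more use of the
Cauchy--Schwarz inequality gives
$$|T_{\ell,b}|\leq(C_2\Lambda^2)^\ell\,C_2^b\,(b/d_0)^{b/4},$$
where $C_2\geq1$ is independent of $\Lambda$ and $C_1$.

Choose $C_1$ so that $2C_2(2/C_1)^{1/4}\leq1/2$, and let
$\mu_0=(8C_2^2\Lambda^4)^{-1}$. Truncate \eqref{eq:T} to $\ell+b\leq2n$, and
let $|\mu|=\mu_0$. The terms with $b=0$ and $\ell\geq2$ sum to at most
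$\mu_0/4$ in modulus. Those with $b\geq1$ sum to at most
$2\sum_{1\leq b\leq2n}(2C_2)^b(b/d_0)^{b/4}$, which tends to $0$ as
$n\to\infty$ by dominated convergence.

By Rouch\'e's theorem, for large $n$ and $|z|\leq1/d_0$ the truncated
equation has exactly one root in $|\mu|<\mu_0$. This root is holomorphic in
$z$ and vanishes at $z=0$. It agrees with the formal solution through order
$z^n$, because the omitted terms have order at least $\ell+b/2>n$. Cauchy's
inequality for $(1-\mu)^{\pm1}$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:main} and Corollary \ref{c:main}}
\label{s:proof}

It remains to estimate the terms of low degree in $\lambda$. Fix a large
$n$, let $s=R\,(n!)^{-1/n}$, and give $\Complex[z]/(z^{n+1})$ the norm
$$\|X\|=\sum_{k\leq n/2}\bigl|[z^k]X\bigr|s^k
+n^{-5/4}\sum_{n/2<k\leq n}\bigl|[z^k]X\bigr|s^k .$$
The product of two monomials of degree greater than $n/2$ is zero in this
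algebra, so $\|XY\|\leq\|X\|\|Y\|$. Also
\begin{equation}\label{eq:top}
\bigl|[z^n]X\bigr|\leq n^{5/4}\,n!\,R^{-n}\|X\| .
\end{equation}

\begin{lemma}\label{l:norm}
Let $\Gamma$ be connected and bridgeless, with $j(\Gamma)\leq j\leq n$. Then
$$\|\cA_\Gamma\|\leq C^En^{-L}\left(1+\frac{n^{j-5/4}}{(j-1)!}\right).$$
In particular, $\|G-1\|\leq C/n$.
\end{lemma}

\begin{proof}
Let $q_k=k!R^{-k}s^k=k!(n!)^{-k/n}$. Stirling's formula gives
$q_k\leq3k(k/n)^k$. So for $L\leq k\leq n/2$ we have
$q_kk^{-L}\leq3k\,2^{L-k}n^{-L}$. Moreover $k^i/(i-1)!\leq2^ike^{k/2}$, and
$e^{1/2}<2$. By \eqref{eq:order} and Proposition \ref{p:diagram}, the first
sum in the norm is at most $C^En^{-L}$.

The sequence $q_k$ is log-convex, $q_n=1$, and $q_{\lfloor n/2\rfloor}$ is
exponentially small. Hence $\sum_{n/2<k\leq n}q_k\leq C$. In this range
$k^{-L}\leq2^Ln^{-L}$, and $k^i/(i-1)!\leq n^j/(j-1)!$ for $i\leq j$. This
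bounds the second sum.
\end{proof}

We take $\nu=P(0)$ as the unknown. By \eqref{eq:P},
$\alpha=1/m=(1+\nu)/G$, so each $\Gamma[P]$ is a polynomial in $\nu$ with
coefficients in $\Complex[[z]]$. Equation \eqref{eq:family} becomes
\begin{equation}\label{eq:fixed}
\nu=\sum_{\Gamma\in\cG\setminus\{\Gamma_0\}}
\lambda^{E-1}w_\Gamma\,\Gamma[P].
\end{equation}
For $0<\delta<1/2$, let $\Psi(\nu,\lambda)$ be the part of the right side in
which $E-1\leq\delta n$.

\begin{prop}\label{p:head}
There are constants $\delta>0$ and $C_3$ such that, for all large $n$,
$$\|\Psi(\nu,\lambda)\|\leq C_3n^{-2}\quad\text{whenever }
\|\nu\|\leq n^{-2}\log n\text{ and }|\lambda|\leq2 .$$
\end{prop}

\begin{proof}
By Lemma \ref{l:norm}, $\|\alpha-1\|\leq C/n$. Let
$\Gamma\neq\Gamma_0$ have $\tau$ loops, and put $j=j(\Gamma)$. Each loop
contributes a factor $\nu$ to $\Gamma[P]$. On each of the other edges we
choose one of the two terms in $P=\alpha D_++(\alpha-1)\delta_0$.

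Suppose the second term is chosen $b$ times. We then get a factor of norm at
most $C^En^{-b}$, multiplied by $\cA_{\Gamma'}$. The graph $\Gamma'$ is
obtained by deleting the $\tau$ loops and contracting the $b$ edges, and we
put $\cA_{\Gamma'}=1$ if no edges are left. Its cycle number is at least
$L-\tau-b$. Its cuts are cuts of $\Gamma$, so it is bridgeless and its
series classes have size at most $j$. Lemma \ref{l:norm} gives
\begin{equation}\label{eq:onegraph}
\|\Gamma[P]\|\leq C^E(\log n)^\tau n^{-L-\tau}
\left(1+\frac{n^{j-5/4}}{(j-1)!}\right).
\end{equation}

We claim that
\begin{equation}\label{eq:insertions}
L+\tau\geq2j-1 .
\end{equation}
This is clear if $j=1$. Otherwise, removing a series class of size $j$
leaves $j$ components, which the removed edges join in a cycle. Thus $L$ is
one more than the sum of their cycle numbers. Since all degrees are even,
the two legs lie in the same component. If one of the other $j-1$ components
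has $V'$ vertices and $E'$ edges, then $2E'+2\geq4V'$, so its cycle number
is at least $V'$. Either this cycle number is at least two, or the component
is a single vertex with a loop. In both cases the component contributes at
least two to $L+\tau$, and the claim follows.

We sum \eqref{eq:onegraph} with the help of \eqref{eq:EL} and
\eqref{eq:weights}. The first term in the parentheses contributes at most
$$\sum_{2\leq L\leq\delta n+1}C^LL!\,n^{-L},$$
which is $O(n^{-2})$ if $\delta$ is small.

For the second term put $p=L+\tau-j+1$. By \eqref{eq:insertions},
$p\geq(L+\tau+1)/2$. Since $L\geq2$, we get $2\leq p\leq2\delta n+2$ and
$E\leq4p$. So at most $C^p$ quadruples $(E,L,\tau,j)$ give the same $p$.
Also $L!/(j-1)!\leq2^L(L-j+1)!=2^L(p-\tau)!$. The second term therefore
contributes at most
$$n^{-1/4}\sum_{2\leq p\leq2\delta n+2}
\left(\frac{C\max(p,\log n)}{n}\right)^p .$$
This is $O(n^{-9/4}\log^2n)$ if $\delta$ is small.
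\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\delta$ be as in Proposition \ref{p:head}, and let $n$ be large. By
Cauchy's inequality, the polynomial map $\Psi(\cdot,\lambda)$ is a
contraction of the ball $\|\nu\|\leq C_3n^{-2}$, uniformly for
$|\lambda|\leq2$. Its fixed point $\tilde\nu(\lambda)$ is holomorphic in
$|\lambda|<2$. The right side of \eqref{eq:fixed} is divisible by $\lambda$,
so that equation determines the Taylor coefficients of $\nu$ in $\lambda$
recursively. It follows that $\tilde m=G/(1+\tilde\nu)$ and $m(z,\lambda)$
have the same coefficient of $z^n\lambda^\ell$ for every
$\ell\leq\delta n$.

Write $[z^n]\,m(z,\lambda)-\gamma_n=\sum_\ell\epsilon_\ell\lambda^\ell$.
We have $\|\tilde m-G\|\leq Cn^{-2}$ for $|\lambda|\leq2$. By
\eqref{eq:top} and Cauchy's inequality,
$$\sum_{\ell\leq\delta n}|\epsilon_\ell|\leq Cn^{-3/4}\,n!\,R^{-n}.$$
Now fix $\Lambda\geq2$ so large that $\Lambda^\delta\geq2eRC_1$. By
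Proposition \ref{p:crude},
$$\sum_{\ell>\delta n}|\epsilon_\ell|\leq4(C_1n)^n\Lambda^{-\delta n}
\leq4\cdot2^{-n}\,n!\,R^{-n}.$$
Setting $\lambda=1$, we obtain
$$a_n(N)=\gamma_n+O\bigl(n^{-3/4}\,n!\,R^{-n}\bigr),$$
and Proposition \ref{p:g} gives the first assertion.

For the reciprocal, we note that
$$\frac1{\tilde m}-(2-G)=\frac{\tilde\nu+(G-1)^2}{G}$$
also has norm $O(n^{-2})$. The same argument then gives
$[z^n](1/m_N)=-\gamma_n+O(n^{-3/4}\,n!\,R^{-n})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Since $0<\theta<\pi$, the sequence $\cos(n\theta+\varphi)$ does not tend to
zero. So the upper limit in \eqref{eq:goal} is $1/R$, for $m_N$ and for
$1/m_N$, and neither series converges for any $z\neq0$.

By Theorem \ref{t:main}, the sign of the $n$th coefficient is determined by
that of $\cos(n\theta+\varphi)$, unless $n$ is within $O(n^{-1/4})$ of a
zero of $x\mapsto\cos(x\theta+\varphi)$. Consecutive zeros are a distance
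$\pi/\theta$ apart, and by \eqref{eq:R} this distance lies strictly between
nine and ten.
\end{proof}

\end{document}
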